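# Fully nonlinear SPDEs with nonlinear, space-dependent rough noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove well-posedness for
$$du=F(t,x,u,Du,D^2u)\,dt+\sum_i H_i(x,u,Du)\,d\mathbf z^i,$$
where $F$ is degenerate elliptic and $\mathbf z$ is a geometric rough path of any dimension and any roughness. For smooth $H_i$, with no convexity, commutation or growth assumption, we prove comparison with Lipschitz solutions, existence up to blow-up, and stability in the rough path topology. Under growth conditions the solutions are global. We also construct the global level-set flow for motion by mean curvature with space-dependent noise that is white in time.

## 1. Introduction

Lions and Souganidis [LS1] proposed a pathwise theory for
$$du=F(t,x,u,Du,D^2u)\,dt+\sum_{i=1}^dH_i(x,u,Du)\,d\mathbf z^i\quad\text{in }(0,T)\times\mathbb R^n.\tag{1}$$
Caruana, Friz and Oberhauser [CFO] solved (1) by rough path methods when $H_i=V_i(x)\cdot Du$, and suggested that rough paths should also help when $H$ is nonlinear. Their proof removes the noise by a change of coordinates, which is not available for nonlinear $H$. This paper treats the nonlinear case.

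### 1.1 Previous results

- Lions and Souganidis treated $H=H(Du)$ and semilinear noise [LS1, LS2, LS3].
- Buckdahn, Keller, Ma and Zhang [BKMZ] gave a complete theory for semilinear $H$. For general $H$ they obtained local classical solutions and comparison with a *classical* semisolution. They left the general comparison principle open.
- For nonlinear $H(x,Du)$ and a *single* signal, well-posedness is known for Riemannian Hamiltonians [FGLS], for convex first-order problems [S1], and under global structural conditions [So].
- For several signals, a result of Lions and Souganidis for $H(x,Du)$, restricted to *Brownian* paths and subject to structural conditions, is reported in [FGLS]. I know of no published proof. Seeger [S2] proved existence for rough signals *assuming* comparison.
- For curvature flow with space-dependent normal noise, Xu and Zhou [XZ] constructed smooth solutions for a short time. Wu and Zhang [WZ] proved existence of martingale solutions for the Kawasaki–Ohta graph equation, with a smallness condition on the noise when $n\ge3$.

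### 1.2 Setting

Fix $q\ge1$. A rough path means a geometric $q$-rough path on $[0,T]$, that is, a limit of smooth paths in the $q$-variation rough path metric. Let $\|\mathbf z\|_J$ be its homogeneous $q$-variation norm on an interval $J$. Call $J$ **$\tau$-small** if $|J|\le\tau^2$ and $\|\mathbf z\|_J\le\tau$. All sufficiently short intervals are $\tau$-small, uniformly along a convergent sequence of rough paths. Write $\langle p\rangle=(1+|p|^2)^{1/2}$.

For (1) we always assume the following.

**(H)** $H=(H_1,\dots,H_d)$ is smooth. It and each of its derivatives are bounded when $(r,p)$ is bounded.

**(F)** $F(t,x,r,p,X)$ is continuous, nondecreasing in $X$, and bounded when $(r,p,X)$ is bounded. For all $R,L\ge1$ there is $C_{R,L}$ such that
$$F(t,x,r,p,X)-\lambda F(t,y,s,\bar p,Y)\le C_{R,L}\,\varepsilon\tag{2}$$
whenever $0<\varepsilon\le R$, $|r|,|s|\le R$, $\lambda\ge1/R$, $|p|\le L$, and
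$$\begin{gathered}\langle p\rangle|x-y|+|r-s|+|\lambda-1|+|p-\lambda\bar p|\le R\varepsilon,\\ Xa\cdot a-\lambda Yb\cdot b\le R\big(\varepsilon|b|^2+\varepsilon^{-1}\langle p\rangle^2|a-b|^2\big)\quad\text{for all }a,b\in\mathbb R^n.\end{gathered}\tag{3}$$
If $H$ does not depend on $r$, only $\lambda=1$ is required.

Condition (F) is a Lipschitz form of the usual structure condition of viscosity theory. It holds for Bellman–Isaacs operators (§1.4).

For a smooth $\varphi$, let $\Phi(t,x,c)$ be the local classical solution of $d\Phi=H(x,\Phi,D\Phi)\,d\mathbf z$ with $\Phi(t_0,x,c)=\varphi(x)+c$. It is constructed by characteristics in §2.

**Definition.** An upper semicontinuous $u$ is a *subsolution* of (1) if
$$h'(t_0)\le F\big(t_0,x_0,\varphi(x_0),D\varphi(x_0),D^2\varphi(x_0)\big)$$
whenever $t_0$ is an interior time, $h\in C^1$, $h(t_0)=0$, and $u(t,x)\le\Phi(t,x,h(t))$ near $(t_0,x_0)$ with equality there. Supersolutions are defined symmetrically, and a solution is both. A *Lipschitz solution* is a solution that is bounded in $W^{1,\infty}(\mathbb R^n)$ on compact time intervals.

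If $H$ does not depend on $r$, then $\Phi(t,x,c)=\Phi(t,x,0)+c$, and this is the Lions–Souganidis definition. For smooth $z$ it is the usual viscosity definition (Lemma 9).

### 1.3 Results

**Theorem 1 (arbitrary Hamiltonians).** Assume (H) and (F), and let $\mathbf z$ be any rough path.

1. Let $u$ be a bounded subsolution and $v$ a bounded supersolution on $[0,T')$. Suppose one of them is Lipschitz in $x$, uniformly in $t$. If $u(0)\le v(0)$, then $u\le v$.
2. Every $u_0\in W^{1,\infty}$ has a unique maximal Lipschitz solution $u$, defined on $[0,T^*)$. It exists on every $\tau$-small interval $[0,t_1)$, where $\tau>0$ depends on $\|u_0\|_{W^{1,\infty}}$ but not on $\mathbf z$. If $T^*<T$, then $\|u(t)\|_{W^{1,\infty}}\to\infty$ as $t\uparrow T^*$.
3. Let $\mathbf z^k\to\mathbf z$ and $T'\le T^*$. Let $u^k$ be uniformly bounded solutions on $[0,T')$ driven by $\mathbf z^k$, with $u^k(0)\to u_0$ locally uniformly. Then $u^k\to u$ locally uniformly.

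Blow-up does occur in this generality, as $u_t=uu_x$ shows.

Let $\mathcal S^j$ be the class of smooth $f(x,r,p)$ with $|\partial_{x,r}^\alpha\partial_p^\beta f|\le C_{\alpha\beta}\langle p\rangle^{j-|\beta|}$ for all $\alpha,\beta$. Let $N(I,\tau)$ be the least number of $\tau$-small intervals into which $I$ can be divided. Call $\mathbf z$ *diffusive* if there is $C$ such that
$$\limsup_{j\to\infty}4^{-j}N(I,2^{-j})\le C|I|\quad\text{for every interval }I.$$
Piecewise smooth paths are diffusive. So is almost every Stratonovich Brownian rough path (§6).

**Theorem 2 (global solutions).** Assume also that $C_{R,L}$ is independent of $L$, and that $|F|\le C_R(1+|r|)$ when $|p|+|X|\le R$. Assume one of the following.

- **(a)** $H\in\mathcal S^1$, and either $H$ is independent of $r$ or both $H_r$ and $H-p\cdot H_p$ belong to $\mathcal S^0$. All rough paths are allowed.
- **(b)** $H=H(x,p)$, and $H_x$ and $H_{pp}$ are bounded together with all their derivatives. Only diffusive rough paths are allowed.

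Then $T^*=T$, and $(\mathbf z,u_0)\mapsto u$ is continuous for uniform convergence of $u_0$ and locally uniform convergence of $u$.

Suppose further that $H$ is independent of $r$ and $F$ is $\kappa$-Lipschitz in $r$. Then existence, uniqueness among bounded solutions, and continuity hold for all $u_0\in BUC(\mathbb R^n)$. Moreover
$$\|u(t)-v(t)\|_\infty\le e^{\kappa t}\|u_0-v_0\|_\infty .$$
A bounded subsolution starting below $u_0$ stays below $u$, and symmetrically for supersolutions.

Our last theorem concerns the singular equation
$$du=\big[\operatorname{tr}(\sigma\sigma^T(x,\nu)D^2u)+f(x,\nu)|Du|\big]dt+\sum_iK_i(x,Du)\,d\mathbf z^i,\qquad\nu=\frac{Du}{|Du|}.\tag{4}$$
Here $\sigma,f$ are bounded and Lipschitz, and $\sigma^T\nu=0$. Each $K_i(x,\xi)$ is positively $1$-homogeneous in $\xi$ and smooth for $\xi\ne0$. It and each of its derivatives are bounded on $\{|\xi|=1\}$.

Taking $\sigma=I-\nu\otimes\nu$, $f=0$ and $K_i=c_i(x)|\xi|$ gives mean curvature flow with normal forcing $\sum c_i(x)\,d\mathbf z^i$. Solutions of (4) are defined in §7 through their level sets.

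**Theorem 3 (level-set flow).** For every rough path and every $u_0\in BUC(\mathbb R^n)$, equation (4) has a unique solution on $[0,T)$. For smooth $z$ it is the viscosity solution. It depends continuously on $(\mathbf z,u_0)$ in the sense of Theorem 2. Among data with $\{u_0\ge0\}$ compact, the sign of $u$ depends only on the sign of $u_0$.

For Brownian motion, Theorems 2 and 3 give almost sure convergence of dyadic Wong–Zakai approximations. In Theorems 2(a) and 3 the solution is a continuous function on all of rough path space. Support theorems, large deviations, and fractional noise with Hurst index above $1/4$ therefore follow as in [CFO, §7].

Theorem 2(b) may overlap with the announced result of Lions and Souganidis. Theorems 1, 2(a) and 3 use no probabilistic property of the signal. We do not optimize the smoothness of $H$. When $H$ depends on $u$, we treat only Lipschitz data.

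### 1.4 Examples

Let $F$ be continuous and of the form
$$F=\inf_\alpha\sup_\beta\big\{\operatorname{tr}(\sigma_{\alpha\beta}\sigma_{\alpha\beta}^T(t,x,r,p)X)+f_{\alpha\beta}(t,x,r,p)\big\}.$$
All bounds below are uniform in $t,\alpha,\beta$. Let a bar denote evaluation at $(t,y,s,\bar p)$. Applying (3) to the columns of $\sigma$ and $\bar\sigma$ bounds the left side of (2) by
$$\sup_{\alpha,\beta}\Big\{R\varepsilon|\bar\sigma|^2+R\varepsilon^{-1}\langle p\rangle^2|\sigma-\bar\sigma|^2+|f-\lambda\bar f|\Big\}.$$
So (F) holds if $\sigma,f$ are bounded and Lipschitz in $(x,r,p)$ for bounded $(r,p)$.

The hypotheses on $F$ in the first sentence of Theorem 2 hold if, in addition,
$$|\sigma|+|\sigma_x|+\langle p\rangle(|\sigma_r|+|\sigma_p|)+\langle p\rangle^{-1}|f_x|+|f_r|+|f_p|\le C$$
and, when $H$ depends on $r$, also $\langle p\rangle|p\cdot\sigma_p|+|f-p\cdot f_p|\le C$. To see this, move from $(x,r,p)$ to $(y,s,\lambda\bar p)$ along a segment, and then from $\lambda\bar p$ to $\bar p$ along a ray. This gives $|\sigma-\bar\sigma|\le C_R\varepsilon/\langle p\rangle$ and $|f-\lambda\bar f|\le C_R\varepsilon$.

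These conditions cover all the examples of $F$ in [CFO, §4]. They also cover the graphical mean curvature operator, for which $\sigma=(I_n\ \,0)(I_{n+1}-\nu\otimes\nu)$ with $\nu=(p,-1)/\langle p\rangle$. Thus the Kawasaki–Ohta equation
$$du=\langle Du\rangle\operatorname{div}\frac{Du}{\langle Du\rangle}\,dt+\langle Du\rangle^{1/2}\sum_ic_i(x)\circ dB^i,\qquad c_i\in C_b^\infty,$$
is globally and pathwise well posed in $BUC$, in every dimension and at every noise intensity. We do not compare this solution with the martingale solutions of [WZ].

### 1.5 Method

As in [LS1], we compare solutions using a smooth solution of the doubled noise equation. The difficulty has been that its lifetime shrinks as the penalization concentrates on the diagonal. Rescaling $x-y$ in the doubled characteristics already appears in [So].

We use cone-shaped barriers for the hypograph and epigraph, and at each point we rescale both $x-y$ and the difference of heights. The doubled Hamiltonian then becomes a difference quotient, formula (8), which is smooth uniformly in the scale. The barriers therefore have a common lifetime. A single estimate, Proposition 11, gives both comparison and the Lipschitz bound.

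Second-order terms are handled by a rough version of the theorem of sums, Proposition 7. It extends the sup-convolution idea of [LS3]; see also [GS]. The formulation through sets follows [BS]. The concave weight in §5 is related to the changes of unknown in [K, LS2].

## 2. Classical solutions of the noise equation

We use one fact about rough differential equations [FV, Chapters 10–11].

**(R)** Vector fields in $C_b^\infty$ generate a flow of smooth diffeomorphisms. If $\|\mathbf z\|_J\le1$, the flow between any two times of $J$ is within $C\|\mathbf z\|_J$ of the identity in $C^k$. The constant depends only on $k$, $q$, the dimensions, and bounds on finitely many derivatives of the fields. The flow, its inverse and their spatial derivatives are continuous in time and converge locally uniformly when the driver converges.

For a smooth $K=(K_1,\dots,K_d)$, the characteristics of $d\phi=K(x,\phi,D\phi)\,d\mathbf z$ are
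$$dx=-K_\xi\,d\mathbf z,\qquad dr=(K-\xi\cdot K_\xi)\,d\mathbf z,\qquad d\xi=(K_x+K_r\xi)\,d\mathbf z .$$
A *classical solution* is a function $\phi$ whose spatial derivatives of all orders are jointly continuous and whose jet graph $\{(t,x,\phi,D\phi)\}$ is invariant under the characteristics, forward and backward, while they remain over its domain. Parameters are treated as extra space variables on which $K$ does not depend.

**Lemma 4.**

1. Every smooth germ $\varphi$ at $x_0$, with jet in the domain of $K$, is the value at time $t_0$ of a unique germ of classical solution. If $\mathbf z^k\to\mathbf z$, these solutions converge with all spatial derivatives on a common neighbourhood of $(t_0,x_0)$. For smooth $z$ they are the usual smooth solutions.
2. If two such germs agree at $(t_0,x_0)$ and are ordered at time $t_0$, they are ordered near $(t_0,x_0)$.
3. Let $\chi(t,x,a)$ be a classical solution with parameter $a$. Suppose $\chi_a=0$ and $\chi_{aa}$ is invertible at some point, and let $a(t,x)$ be the nearby critical point. Then $\chi(t,x,a(t,x))$ is a classical solution.

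*Proof.* (1) Cut off the characteristic fields outside a neighbourhood of the jet of $\varphi$ at $x_0$. Let $(x_t,r_t,\xi_t)(y)$ start from $(y,\varphi(y),D\varphi(y))$, for $y$ in a small ball.

By (R), for small $\|\mathbf z\|_J$ these curves do not see the cutoff, and $y\mapsto x_t(y)$ is $C^2$-close to the identity. It is a diffeomorphism onto a set containing the ball of half the radius. Put $\phi(t)=r_t\circ x_t^{-1}$.

The identity $D_yr_t=\xi_t\cdot D_yx_t$ holds for smooth $z$ and passes to the limit. Hence $D\phi(t)=\xi_t\circ x_t^{-1}$, and $\phi$ is a classical solution. Uniqueness follows by tracing characteristics back to $t_0$. Convergence follows from (R).

For (2) and (3), note that along a characteristic a parameter $a$ is constant and $d\chi_a=K_r\chi_a\,d\mathbf z$. So each component of $\chi_a$ keeps its sign, and $\{\chi_a=0\}$ is invariant. The latter fact gives (3). For (2), apply the former to the data $(1-a)\varphi_1+a\varphi_2$, $a\in[0,1]$. ∎

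By approximation and Lemma 4(1), the usual rules for affine changes of variables, sums of solutions in separate variables, and passage to level sets hold for rough drivers too.

**Lemma 5 (uniform lifetime).** Let $K$ be independent of $r$. Let $\theta$ be a function and $\mathcal D$ a set, with an affine chart centred at each point of $\mathcal D$. Suppose there are $R_0>0$ and constants $b_k$ such that, in every chart:

1. $\theta$ is smooth on $B_{R_0}$, with $|D^k\theta|\le b_k$ for $k\ge2$;
2. the Hamiltonian satisfies $|D^kK|\le b_k$ on $B_{R_0}\times B_{R_0}(D\theta(0))$ for $k\ge0$;
3. the transition map to any chart whose ball meets this ball is $b_0$-Lipschitz.

Then for every $\eta>0$ there is $\tau=\tau(\eta,R_0,(b_k))>0$ with the following property. If $t_0\in J$ and $\|\mathbf z\|_J\le\tau$, there is a classical solution $\Theta$ on $J\times O$, with $O\supset\mathcal D$ open and $\Theta(t_0)=\theta$. In every chart,
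$$|D^k(\Theta(t)-\theta)(0)|\le\eta\qquad(k=0,1,2).$$

*Proof.* In each chart subtract the affine part of $\theta$, which only translates the momentum variable. The construction above then has uniform constants. It gives a solution on $J\times B_{R_1}$, for a fixed $R_1>0$, which is $C\tau$-close to $\theta$ in $C^2$ and whose characteristics move by at most $C\tau$.

Take a point lying in the balls $B_{R_1/2}$ of two charts. By hypothesis 3, the characteristic of the first solution through it stays in the domain of the second when $\tau$ is small. At time $t_0$ it lies on the jet graph of $\theta$. It therefore lies on the jet graphs of both solutions at all times. So the solutions agree on overlaps of the half balls. ∎

## 3. Flows of sets

Let $\Gamma\subset\mathbb R^N\setminus\{0\}$ be open, and let $K(x,\xi)$ be smooth on $\mathbb R^N\times\Gamma$. Let $G(t,x,\xi,Q)$ be continuous for $\xi\in\Gamma$ and nondecreasing in the symmetric matrix $Q$. Put $J=[t_0,t_1)$.

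A relatively closed set $A\subset J\times\mathbb R^N$ is a **subflow** if
$$h'(t)\le G(t,x,D\phi,D^2\phi)$$
at every local minimum of $(\phi+h)|_A$ with $t>t_0$. Here $h=h(t)$ is $C^1$, and $\phi$ is a local classical solution of $d\phi=K(x,D\phi)\,d\mathbf z$, so in particular $D\phi\in\Gamma$. A **superflow** satisfies the reverse inequality at local maxima.

Write $A_t$ for the time slices. A set $A$ is **accessible** if $\operatorname{dist}(x,A_{t'})\to0$ as $t'\uparrow t$, whenever $(t,x)\in A$ and $t>t_0$.

**Lemma 6 (stability).** Let $A^k$ be subflows for $\mathbf z^k\to\mathbf z$. Then $\limsup A^k$, the set of all subsequential limits of points of $A^k$, is a subflow for $\mathbf z$. The same holds for superflows.

*Proof.* Consider a local minimum at $(\hat t,\hat x)$. Add $|x-\hat x|^4$ to the datum $\phi(\hat t)$ and $(t-\hat t)^2$ to $h$. By Lemma 4(2), the minimum becomes strict. Let $\phi^k$ have the same datum and driver $\mathbf z^k$. Along a subsequence, $(\phi^k+h)|_{A^k}$ has local minima converging to $(\hat t,\hat x)$. Pass to the limit using Lemma 4(1). ∎

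For a subflow $A$ and a superflow $B$, put
$$A*B=\{(t,x,y):x\in A_t,\ y\in B_t\}.$$
This set is accessible if $A$ and $B$ are. The *doubled equation* is
$$d\Theta=\big[K(x,D_x\Theta)-K(y,-D_y\Theta)\big]d\mathbf z.\tag{5}$$

**Proposition 7 (rough theorem of sums).** Let $\Theta$ be a classical solution of (5) and $h\in C^1$. Suppose $(\Theta+h)|_{A*B}$ has a local minimum at $(\hat t,\hat x,\hat y)$, with $\hat t>t_0$. For every $\eta>0$ there are symmetric $Q,\bar Q$ such that, at this point,
$$\operatorname{diag}(Q,-\bar Q)\le D^2\Theta+\eta I,\qquad h'\le G(\hat t,\hat x,D_x\Theta,Q)-G(\hat t,\hat y,-D_y\Theta,\bar Q).$$

We use the parabolic theorem of sums [CIL, Theorem 8.3] in the following form. Suppose $U,V$ are upper semicontinuous and
$$U(t,a)+V(t,b)-h(t)-\tfrac12E(a,b)\cdot(a,b)$$
has a local maximum at $(\hat t,0,0)$. Suppose the time components of the parabolic superjets of $U,V$ are bounded above nearby. Then for each $\eta>0$ there are limiting superjets $(\alpha,0,Q)$ of $U$ and $(\beta,0,-\bar Q)$ of $V$ at $(\hat t,0)$, with $\alpha+\beta=h'(\hat t)$ and $\operatorname{diag}(Q,-\bar Q)\le E+\eta I$.

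*Proof.* Normalize so that $\hat x=\hat y=0$ and $\Theta=h=0$ at the minimum. At that point put $\xi=D_x\Theta$, $\bar\xi=-D_y\Theta$ and $E=D^2\Theta+\frac\eta3I$. Choose $\kappa>\|E\|$ so large that $E_\kappa=E(I-E/\kappa)^{-1}\le E+\frac\eta3I$. For all $w,w'$,
$$Ew\cdot w\le\kappa|w-w'|^2+E_\kappa w'\cdot w'.$$

*Step 1: removing the noise.* Let $\Phi,\Psi$ be the classical solutions of the undoubled equation with data
$$\Phi(\hat t,x,a)=\xi\cdot x+\tfrac\kappa2|x-a|^2,\qquad\Psi(\hat t,y,b)=\bar\xi\cdot y-\tfrac\kappa2|y-b|^2.$$
Then, near $(\hat t,0,0,0,0)$,
$$\Theta(t,x,y)\le\Phi(t,x,a)-\Psi(t,y,b)+\tfrac12E_\kappa(a,b)\cdot(a,b).\tag{6}$$
Indeed, (6) holds at time $\hat t$ by Taylor's formula, both sides solve (5), and Lemma 4(2) applies.

Fix a small $\rho>0$. For $x\in A_{\hat t}$ with $|x|\le\rho$, the inequality $\Theta(\hat t,x,0)\ge0$ gives
$$\Phi(\hat t,x,0)\ge\tfrac12(\kappa-\|E\|)|x|^2.\tag{7}$$
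The same bound holds for $-\Psi$ on $B_{\hat t}$. By closedness there is $c>0$ such that, for $(t,a,b)$ near $(\hat t,0,0)$, we have $\Phi>c$ on $A_t\cap\{|x|=\rho\}$ and $-\Psi>c$ on $B_t\cap\{|y|=\rho\}$. Define
$$U(t,a)=\max\Big(-c,\max_{x\in A_t,\,|x|\le\rho}-\Phi(t,x,a)\Big),\qquad V(t,b)=\max\Big(-c,\max_{y\in B_t,\,|y|\le\rho}\Psi(t,y,b)\Big).$$
These functions are upper semicontinuous and vanish at $(\hat t,0)$. Near $(\hat t,0,0)$,
$$U(t,a)+V(t,b)\le h(t)+\tfrac12E_\kappa(a,b)\cdot(a,b).$$
This follows from (6) if neither function equals $-c$, and from upper semicontinuity otherwise.

*Step 2: the jets of $U$.* Let $(\alpha,\zeta,Q)$ be a parabolic superjet of $U$ at a nearby point $(t',a')$. If $U(t',a')=-c$, then $U$ has a minimum there, so $\alpha=0$.

Otherwise the inner maximum is attained at some $x'$ with $|x'|<\rho$. Given $\eta'>0$, choose $h_1\in C^1$ with $h_1'(t')=\alpha$, and a quadratic $P(a)$ with Hessian $Q+\eta'I$, so that $U-h_1-P$ has a local maximum at $(t',a')$. Put $\chi=\Phi+P$. Then $\chi+h_1$, restricted to $x\in A_t$, has a local minimum at $(t',x',a')$.

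Hence $\chi_a=0$ there. Since $\eta'$ is arbitrary, $\Phi_{aa}+Q\ge0$, so $\chi_{aa}>0$. By Lemma 4(3), the local envelope $\psi=\min_a\chi$ is a classical solution. As $(\psi+h_1)|_A$ has a local minimum,
$$\alpha\le G(t',x',\Phi_x,D^2\psi).$$
Now $D^2\psi\,w\cdot w=\min_{w'}D^2\chi\,(w,w')\cdot(w,w')$. Take first $w'=0$ and then $w'=w$, and let $\eta'\to0$. This gives
$$\alpha\le G(t',x',\Phi_x,\Phi_{xx}),\qquad\alpha\le G(t',x',\Phi_x,Q+\Sigma),$$
where $\Sigma=\Phi_{xx}+\Phi_{xa}+\Phi_{ax}+\Phi_{aa}$ is continuous and vanishes at time $\hat t$.

*Step 3: conclusion.* The first inequality, and its analogue for $V$, allow us to apply the theorem of sums. It gives limiting superjets with
$$\alpha+\beta=h'(\hat t),\qquad\operatorname{diag}(Q,-\bar Q)\le E_\kappa+\tfrac\eta3I.$$
Along a sequence defining the limiting superjet of $U$ we have $U\to0$, so (7) forces $x'\to0$. The second inequality of Step 2 then gives $\alpha\le G(\hat t,0,\xi,Q)$. Symmetrically, $\beta\le-G(\hat t,0,\bar\xi,\bar Q)$. Add these two inequalities. ∎

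All barrier arguments below use the next lemma.

**Lemma 8 (barriers).** Let $\mathcal C\subset J\times\mathbb R^m$ be relatively closed, and let $\theta$ be a function of the space variable that is continuous on $\mathcal C$. Assume:

- $\mathcal C\cap\{\theta\le4\}$ is bounded, and $\theta\ge4$ on $\mathcal C_{t_0}$;
- $\Theta$ is continuous on $\mathcal C\cap\{0\le\theta\le4\}$, with $|\Theta-\theta|\le\frac14$ there;
- for every $h\in C^1$, we have $h'\le\Lambda$ at each local minimum of $(\Theta+h)|_{\mathcal C}$ with $t>t_0$ and $0<\theta<4$, where $0\le\Lambda|J|\le1$;
- either $\theta>0$ on $\mathcal C$, or $\mathcal C$ is accessible.

Then $\theta\ge2$ on $\mathcal C$.

*Proof.* Let $t_2>t_0$ be the first time at which $\mathcal C$ meets $\{\theta\le0\}$, or $t_2=t_1$ if there is none. If $\mathcal C\cap\{t<t_2,\ \theta\le4\}$ is nonempty, then for $\beta>0$ the function
$$\Theta+\Lambda(t-t_0)+\beta/(t_2-t)$$
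attains its minimum on this set. The added function of time has derivative greater than $\Lambda$, so the minimum occurs where $\theta=4$. It is therefore at least $15/4$.

Letting $\beta\to0$ gives $\theta\ge5/2$ for $t<t_2$. The last hypothesis now rules out $t_2<t_1$. ∎

## 4. Graphs as flows

For equation (1), take $N=n+1$ and $\Gamma=\{(\xi,-\mu):\mu>0\}$. With $p=\xi/\mu$ and $\iota_pa=(a,p\cdot a)$, set
$$K=\hat H(x,r,\xi,\mu):=\mu H(x,r,p),\qquad G=\mu F\big(t,x,r,p,\mu^{-1}\iota_p^TQ\,\iota_p\big).$$
The level sets of a classical solution for $K$ are graphs of classical solutions for $H$, and conversely. If a level set of $\phi$ is the graph of $\varphi$, then $D\varphi=p$ and $D^2\varphi=\mu^{-1}\iota_p^TD^2\phi\,\iota_p$.

**Lemma 9.** A function $u$ is a subsolution if and only if $\{r\le u\}$ is a subflow. It is a supersolution if and only if $\{r\ge u\}$ is a superflow. For smooth $z$, these are the usual viscosity notions.

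*Proof.* We treat subsolutions. Suppose the hypograph is a subflow. Given $\Phi$ as in the definition, define $\phi$ by $\Phi(t,x,-\phi(t,x,r))=r$. Then $\phi(t_0)=\varphi(x)-r$, and $\phi+h$ has a local minimum on the hypograph. This gives the subsolution inequality.

Conversely, let $u$ be a subsolution. Suppose $\phi+h$ has a local minimum on its hypograph at $(t_0,x_0,r_0)$, where $\phi=h=0$ and $\phi_r=-\mu$. Write $\{\phi=-c\}$ as the graph of $\tilde\Phi(t,x,c)$, and put $\varphi=\tilde\Phi(t_0,\cdot,0)$. Then $u\le\tilde\Phi(t,x,h(t))$ nearby, with equality at $(t_0,x_0)$.

Let $\Phi$ have data $\varphi+\eta|x-x_0|^2+c$. Taylor's formula and Lemma 4(2) give
$$\tilde\Phi(t,x,c)\le\Phi(t,x,c/\mu+C_\eta c^2).$$
Test $u$ with $h/\mu+C_\eta h^2$ and let $\eta\to0$. This gives $h'\le G$.

For smooth $z$, the function $\Phi(t,x,h(t))$ is an ordinary test function, with time derivative $H\cdot\dot z+h'$ at the contact point. Conversely, a smooth test function $\psi$ is touched from above by such a function. Take $\varphi=\psi(t_0)+\eta|x-x_0|^2$ and $h=(\psi_t-H\cdot\dot z)(t-t_0)+C_\eta(t-t_0)^2$, with the coefficient evaluated at the contact point. ∎

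By Lemmas 6 and 9, upper half-relaxed limits of uniformly bounded subsolutions are subsolutions, even when the drivers vary and converge. The symmetric statement holds for supersolutions.

**Lemma 10.** Let $u$ be a bounded subsolution on $J=[t_0,t_1)$, and let $M\ge1$.

1. If $|u|\le M$ and $J$ is $\tau(M,\eta)$-small, then $u(t,x_0)\le\sup_{B_\eta(x_0)}u(t_0)+\eta$.
2. If $u(t_0)\le M$ and $J$ is $\tau(M)$-small, then $u\le M+1$. Under the hypotheses on $F,H$ of Theorem 2, it suffices that $\|\mathbf z\|_J\le\tau$ and $|J|\le\tau/M$, with $\tau$ independent of $M$.

The symmetric statements hold for supersolutions.

*Proof.* Suppose $u\le M'$ and $u(t_0)\le\varphi$, where $\varphi$ is smooth and tends to infinity at infinity. Put
$$\theta=4e^{(\varphi(x)-r)/\eta},\qquad\mathcal D=\{\varphi(x)\le r\le M'\}.$$
On $\mathcal D$, the gradient $D\theta$ lies in a compact subset of $\Gamma$. Lemma 5, in translated standard coordinates, gives $\Theta$. Apply Lemma 8 to the hypograph, with $\Lambda$ a bound for $G(t,\cdot,D\Theta,D^2\Theta)$. We obtain $u\le\varphi+\eta$.

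The constants depend only on $\eta$, on $M'-\inf\varphi$, on the derivatives of $\varphi$ near $\mathcal D$, and on the bounds for $F,H$ at those heights.

For (1), take $\varphi=\sup_{B_\eta(x_0)}u(t_0)+2M|x-x_0|^2/\eta^2$.

For (2), first assume $u\le M+2$. Take $\varphi=M+\beta\langle x\rangle$ and $\eta=1$, and let $\beta\to0$. Under the hypotheses of Theorem 2, the bounds for $H$ are independent of $M$, and $\Lambda\le CM$.

Finally, by (1), $\sup u(t)$ increases by at most $1$ over time steps of some fixed positive length. Induction over such steps removes the assumption $u\le M+2$. ∎

Part (1), applied from arbitrary initial times, shows that hypographs of bounded subsolutions are accessible. So are epigraphs of bounded supersolutions.

## 5. The two-point estimate

**Proposition 11.** Let $M\ge1$ and $L\ge2M$. Let $u$ be a subsolution and $v$ a supersolution on $J=[t_0,t_1)$, with $|u|,|v|\le M$ and
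$$u(t_0,x)-v(t_0,y)\le L|x-y|\quad\text{for all }x,y.$$

- **(I)** If $J$ is $\tau(M,L)$-small, then $u(t,x)-v(t,y)\le6L|x-y|$ on $J$.

Suppose also that $u=v$ is Lipschitz in $x$, uniformly on $J$.

- **(II)** Under the hypotheses on $F,H$ of Theorem 2(a), the same conclusion holds with $\tau=\tau(M)$.
- **(III)** Under the hypotheses on $F,H$ of Theorem 2(b), if $J$ is $\tau(M)/L$-small, then $\operatorname{Lip}u(t)\le L+2/L$ on $J$.

*Proof.* Steps 1–3 prove (I) and (II). Constants may depend on $M$, and in case I also on $L$. They never depend on the parameter $\gamma\in(0,\frac14]$ or on the point considered.

*Step 1: the barrier and its charts.* Let
$$\mathcal C=\{(t,x,r,y,s):r\le u(t,x),\ s\ge v(t,y)\},$$
which is accessible. Put $g(s)=2-\exp(-s-M-1)$. On $[-M,M]$ we have $1\le g\le2$, $g'>0$ and $g''\le-c<0$. If $H$ is independent of $r$, take $g\equiv1$ instead. Define
$$m(x,y)=\begin{cases}L\big(|x-y|^2+\gamma^2\langle y\rangle^2\big)^{1/2}&\text{in case I},\\ L|x-y|^{1-\gamma}\langle y\rangle^\gamma&\text{in cases II and III},\end{cases}\qquad\theta=5-\frac{(r-s)_+}{g(s)\,m(x,y)}.$$
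In cases II and III, set $\theta=5$ on $x=y$. The Lipschitz continuity of $u$ makes $\theta$ continuous on $\mathcal C$. Since $m\ge\min(L|x-y|,2M)$, we have $\theta\ge4$ on $\mathcal C_{t_0}$.

On $\mathcal C\cap\{\theta\le4\}$ we have $|r|,|s|\le M$ and $m\le r-s\le2M$, so $|x-y|\le1$. This set is bounded. In case I this follows from $L\gamma\langle y\rangle\le2M$, and in the other cases from $L\langle y\rangle^\gamma\le\sup_J\operatorname{Lip}u$.

Let $\mathcal D$ be the spatial projection of $\mathcal C\cap\{0\le\theta\le4\}$. At a point of $\mathcal D$, freeze the numbers
$$\varepsilon=m,\qquad\delta=\begin{cases}m/L&\text{in case I},\\|x-y|&\text{otherwise},\end{cases}\qquad\ell=\varepsilon/\delta.$$
Thus $\varepsilon\le2M$ and $|x-y|\le\delta\le1$. Also $\ell\ge L$, with equality in case I. Use the chart $(y,s,e,\rho)$, centred at this point, defined by
$$x=y+\delta e,\qquad r=s+\varepsilon\rho.$$

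On a ball of fixed radius in this chart, the explicit formulas show that $m/\varepsilon$ lies in $[\frac12,2]$ and has bounded derivatives. In cases II and III, also $\frac12\le|e|\le2$. At the centre, $1\le\rho/g\le5$, and nearby
$$\theta=5-\frac{\rho}{g(s)\,(m/\varepsilon)}.$$
So hypotheses 1 and 3 of Lemma 5 hold.

*Step 2: the doubled Hamiltonian.* Let $(\pi,\omega,\zeta,-\mu)$ be the momenta dual to $(y,s,e,\rho)$. By the chain rule,
$$D_{(x,r)}\Theta=\varepsilon^{-1}(\ell\zeta,-\mu),\qquad-D_{(y,s)}\Theta=\varepsilon^{-1}\big(\ell\zeta-\varepsilon\pi,\,-(\mu+\varepsilon\omega)\big).$$
By homogeneity, the Hamiltonian of (5) in the chart is
$$\begin{aligned}\mathcal K&=\varepsilon^{-1}\big[\hat H(y+\delta e,s+\varepsilon\rho,\ell\zeta,\mu)-\hat H(y,s,\ell\zeta-\varepsilon\pi,\mu+\varepsilon\omega)\big]\\&=\int_0^1\Big[\mu_\beta\big(\ell^{-1}e\cdot H_x+\rho H_r\big)+\pi\cdot H_p-\omega\,(H-p\cdot H_p)\Big]d\beta.\end{aligned}\tag{8}$$
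Here $\mu_\beta=\mu+\beta\varepsilon\omega$, and the functions of $(x,r,p)$ are evaluated at
$$\big(y+(1-\beta)\delta e,\ s+(1-\beta)\varepsilon\rho,\ \ell w_\beta\big),\qquad w_\beta=\frac{\zeta-\beta\delta\pi}{\mu_\beta}.$$

The momenta of $\theta$ at the centre are bounded, with $\mu=1/g\ge\frac12$ and $\omega=\rho g'/g^2\ge0$. So $\mu_\beta\ge\frac14$ on a fixed neighbourhood. In case I, (H) now bounds $\mathcal K$ and all its derivatives there.

In case II, at the centre, $|\zeta|=(1-\gamma)\rho/g$ and $|\pi|\le\gamma\rho/g$. Hence $|w_\beta|$ is bounded above and below on a fixed neighbourhood. For $f\in\mathcal S^j$, the function $\ell^{-j}f(x,r,\ell w)$ has bounded derivatives on any fixed annulus in $w$, uniformly in $\ell\ge1$. So $\mathcal K$ and its derivatives are bounded independently of $L$.

If $H$ is independent of $r$, neither $\theta$ nor $\mathcal K$ depends on the chart variable $s$. We then drop this variable and set $\omega=0$. No hypothesis on $H-p\cdot H_p$ is needed.

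Lemma 5 now gives a solution $\Theta$ of (5) near $J\times\mathcal D$. At the centre of every chart it is $\eta$-close to $\theta$ in $C^2$, where $\eta\le\frac14$ is a small constant fixed below.

*Step 3: the drift.* Suppose $(\Theta+h)|_{\mathcal C}$ has a local minimum with $t>t_0$ and $0<\theta<4$. Use the chart centred at this point, and let $(\pi,\omega,\zeta,-\mu)$ be the gradient of $\Theta$. Put
$$\lambda=1+\frac{\varepsilon\omega}\mu,\qquad p=\frac{\ell\zeta}\mu,\qquad\bar p=\frac{\ell\zeta-\varepsilon\pi}{\lambda\mu}.$$
For small $\eta$, the numbers $\mu$, $\lambda$ and $\langle p\rangle/\ell$ are bounded above and below. Also $p-\lambda\bar p=\varepsilon\pi/\mu$ and $0<r-s\le10\varepsilon$. This proves the first line of (3).

Take $Q,\bar Q$ from Proposition 7, with an error $\eta'I$ to be chosen, and put
$$X=\frac\varepsilon\mu\,\iota_p^TQ\,\iota_p,\qquad Y=\frac\varepsilon{\lambda\mu}\,\iota_{\bar p}^T\bar Q\,\iota_{\bar p}.$$
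Then
$$h'\le\frac\mu\varepsilon\big[F(t,x,r,p,X)-\lambda F(t,y,s,\bar p,Y)\big].\tag{9}$$
With $W=(a,p\cdot a,b,\bar p\cdot b)$, we also have
$$Xa\cdot a-\lambda Yb\cdot b\le\frac\varepsilon\mu\big(D^2\Theta[W,W]+\eta'|W|^2\big).$$
Put $\Delta=|b|+|a-b|/\delta$. Choose $\eta'$, depending on the point, so that $\eta'|W|^2\le\Delta^2$ for all $a,b$.

In the chart, $W$ has components
$$\Big(b,\ \ \bar p\cdot b,\ \ \frac{a-b}\delta,\ \ \frac\zeta\mu\cdot\frac{a-b}\delta+\frac\pi\mu\cdot b+\frac\omega\mu\,\bar p\cdot b\Big).$$
Thus
$$W=(\bar p\cdot b)\,Z+O(\Delta),\qquad Z=\partial_s+\frac\omega\mu\,\partial_\rho.$$

If $H$ is independent of $r$, then $\lambda=1$ and $D^2\Theta[Z,\cdot]=0$. So $D^2\Theta[W,W]\le C\Delta^2$.

Otherwise, the vector corresponding to $Z$ for the function $\theta$ is $Z_0=\partial_s+(\rho g'/g)\partial_\rho$. At the centre,
$$D^2\theta[Z_0,Z_0]=\rho\Big(\frac{g''}{g^2}-\frac{2g'^2}{g^3}\Big)+\frac{2\rho g'^2}{g^3}=\frac{\rho g''}{g^2}\le-\frac c2.$$
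For small $\eta$ it follows that $D^2\Theta[Z,Z]\le-c/4$. Therefore
$$D^2\Theta[W,W]\le-\tfrac c4(\bar p\cdot b)^2+C|\bar p\cdot b|\,\Delta+C\Delta^2\le C'\Delta^2.$$

In either case the second line of (3) follows, because $\varepsilon/\delta^2=\ell^2/\varepsilon\le C\langle p\rangle^2/\varepsilon$. By (2) and (9), $h'\le\Lambda$ for a constant $\Lambda$.

Lemma 8 gives $\theta\ge2$ on $\mathcal C$. Hence $u(t,x)-v(t,y)\le6m(x,y)$. Letting $\gamma\to0$ proves (I) and (II).

*Step 4: case III.* We may assume $\operatorname{Lip}u\le12L$ on $J$. Indeed, the desired bound is at most $2L$, and by (I) it implies the bound $12L$ for a further fixed time. The assumption is then removed by induction, as in Lemma 10.

It follows that $L\le\ell\le12L$. Take $\gamma\le L^{-2}$ and use the steeper barrier
$$\theta^\sharp=4+L^2(\theta-4).$$
At points of $\mathcal D$ with $0\le\theta^\sharp\le4$, use the finer chart $(y,Le,L\rho)$. In this chart the derivatives of $\theta^\sharp$ of order at least two are bounded, since every derivative involving $y$ carries a factor $\gamma$.

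Write the momenta in this chart as $(\pi',\zeta',-\mu')=(L^2\pi,L\zeta,-L\mu)$. At the centre, $|\pi'|\le5$. By (8) and homogeneity, the Hamiltonian divided by $L$ is
$$\int_0^1\Big[\frac L\ell\,\mu\,e\cdot H_x+\frac1L\,\pi'\cdot H_p\Big]d\beta.$$
The argument $\ell w_\beta$ is $O(L)$, and its derivatives in the new momenta are bounded. Also $|H_p|\le C\langle p\rangle$. Under the hypotheses of Theorem 2(b), this Hamiltonian is therefore bounded with all its derivatives near the centre.

Apply Lemma 5 with the driver dilated by $L$. It gives a solution $\Theta^\sharp$ of (5) whenever $L\|\mathbf z\|_J\le\tau$. The function $\Theta=4+L^{-2}(\Theta^\sharp-4)$ also solves (5), and it is $\eta$-close to $\theta$ in $C^2$ in the original chart.

Step 3 therefore gives $h'\le\Lambda L^2$ at local minima of $(\Theta^\sharp+h)|_{\mathcal C}$. Since $|J|\le\tau^2/L^2$, Lemma 8 gives $\theta^\sharp\ge2$. That is, $r-s\le(1+2L^{-2})m$ on $\mathcal C$. Let $\gamma\to0$. ∎

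## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

(1) Suppose $u(t_0)\le v(t_0)$ and one of the two is $L$-Lipschitz. Then the hypothesis of Proposition 11 holds. Taking $x=y$ in (I) gives $u\le v$ for a further time that is independent of $t_0$. Iterate.

(2) First let $z$ be smooth, and let $|u_0|\le M$. For a suitable $C_0$ and $t<1/C_0$, the functions $M+C_0t$ and $-M-C_0t$ are a supersolution and a subsolution. Let $u_0^\eta$ be a mollification of $u_0$ within distance $\eta$ of it. For large $C_\eta$,
$$\max(u_0^\eta-\eta-C_\eta t,\,-M-C_0t),\qquad\min(u_0^\eta+\eta+C_\eta t,\,M+C_0t)$$
are a subsolution below $u_0$ and a supersolution above $u_0$.

Perron's construction [CIL, §4] gives a function $w$ between all these barriers whose upper envelope $w^*$ is a subsolution and whose lower envelope $w_*$ is a supersolution. This part of the construction does not use comparison. Both envelopes equal $u_0$ at time $0$. By Proposition 11(I), $w^*=w_*$ is a Lipschitz solution for a time depending only on $\|u_0\|_{W^{1,\infty}}$ and $\|\dot z\|_\infty$.

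By (1), solutions on overlapping intervals agree. So the solution continues as long as its $W^{1,\infty}$ norm stays bounded. Lemma 10(2) and Proposition 11(I) bound this norm on $\tau$-small intervals, with both $\tau$ and the bound independent of $z$.

For a rough $\mathbf z$, take smooth $z^k\to\mathbf z$. On any $\tau/2$-small interval, the corresponding solutions exist and are uniformly bounded for large $k$. Their half-relaxed limits $\overline u\ge\underline u$ are a subsolution and a supersolution. Both equal $u_0$ at time $0$, by Lemma 10(1). Proposition 11(I) gives
$$\overline u(t,x)-\underline u(t,y)\le C|x-y|.$$
So they coincide and form a Lipschitz solution. Uniqueness follows from (1), and restarting gives the blow-up alternative.

(3) The half-relaxed limits of $u^k$ are a subsolution and a supersolution, with initial value $u_0$ by Lemma 10(1). By (1), $\overline u\le u\le\underline u$. This is locally uniform convergence. ∎

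### Proof of Theorem 2

Suppose $T^*<T$. By Lemma 10(2), $\|u(t)\|_\infty$ needs time at least $c/M$ to pass from $M$ to above $M+1$. Since $\sum1/M$ diverges, $|u|\le M$ on $[0,T^*)$ for some $M$. This bound is uniform for bounded sets of data and convergent sequences of drivers.

In case (a), finitely many applications of Proposition 11(II) bound $\operatorname{Lip}u$ up to $T^*$. This is a contradiction.

In case (b), let $\tau=\tau(M)$ be as in (III). Let $I=[t_0,T^*]$ with $0<|I|\le\tau^2/(16C)$, where $C$ is the diffusivity constant. Put $L_j=\tau2^{j-1}$. For large $j$ we have $L_j\ge\max(2M,\operatorname{Lip}u(t_0))$, and $I$ splits into
$$N\le2C|I|4^j\le L_j^2/2$$
intervals that are $2^{-j}$-small. These intervals are $\tau/L$-small for every $L\le2L_j$. Repeated use of (III) gives
$$\operatorname{Lip}u\le L_j+2N/L_j\le2L_j$$
up to $T^*$. This is again a contradiction.

Continuity now follows from Theorem 1(3) and the uniform bound on $u$.

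For the last assertions, let $v$ be a Lipschitz solution and $\beta\ge0$. By the definition, $v+\beta e^{\kappa t}$ is a supersolution and $v-\beta e^{\kappa t}$ is a subsolution. Theorem 1(1) then gives the stated estimate for Lipschitz data.

Approximate $u_0\in BUC$ uniformly by Lipschitz data $u_0^j$. The solutions $u^j$ converge uniformly to a solution $u$, and the estimate passes to the limit. Any bounded subsolution $w$ with $w(0)\le u_0$ satisfies
$$w\le u^j+e^{\kappa t}\|u_0-u_0^j\|_\infty.$$
Hence $w\le u$, and symmetrically for supersolutions. This gives uniqueness, and the proof of Theorem 1(3) gives continuity. ∎

### Brownian motion is diffusive

Take $2<q<3$, and cover $I$ by $\lceil4^j|I|\rceil$ consecutive intervals $I_i$ of length $4^{-j}$. Since $J\mapsto\|\mathbf B\|_J^q$ is continuous and superadditive,
$$N(I_i,2^{-j})\le1+(2^j\|\mathbf B\|_{I_i})^q.$$
The right sides are independent. By scaling, their law does not depend on $i$ or $j$, and it has all moments [FV, Chapter 13]. Chebyshev's inequality and the Borel–Cantelli lemma give the required bound almost surely for every rational interval, and hence for every interval.

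## 7. Proof of Theorem 3

Take $N=n$ and $\Gamma=\mathbb R^n\setminus\{0\}$, and let $G$ be the drift in (4). A bounded continuous $u$ is a **solution of (4)** if, for every $c$, the set $\{u\ge c\}$ is an accessible subflow and $\{u\le c\}$ is an accessible superflow.

For smooth $z$ we use the classical level-set theory [BSS, G]. Each $u_0\in BUC$ has a bounded continuous viscosity solution. The indicators of $\{u\ge c\}$ and $\{u>c\}$ are a viscosity subsolution and supersolution, respectively. This gives the flow inequalities. Accessibility follows by comparison with shrinking balls $|x-x_0|^2<\eta^2-C(t-t')$. So the viscosity solution is a solution in the present sense.

*Step 1: uniform propagation.* Let $A$ be an accessible subflow on a $\tau(\delta)$-small interval $[t_0,t_1)$. We claim that
$$A_t\subset\{x:\operatorname{dist}(x,A_{t_0})<\delta\}.\tag{10}$$
If $\operatorname{dist}(x_0,A_{t_0})\ge\delta$, take $\theta=5|x-x_0|/\delta-1$. It is smooth with nonzero gradient on $\{0\le\theta\le4\}$. Lemmas 5 and 8 give $\theta\ge2$ on $A$, so $x_0\notin A_t$. This proves (10). The same holds for superflows, by reversing the signs of the test functions.

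The bound (10) is uniform along convergent sequences of drivers. Hence the upper limit of accessible flows in Lemma 6 is accessible. Its initial slice is the upper limit of the initial slices.

*Step 2: avoidance.* Let $A$ be an accessible subflow and $B$ an accessible superflow. We claim that
$$\operatorname{dist}(A_t,B_t)\ge c_{\mathbf z}\min\big(1,\operatorname{dist}(A_0,B_0)\big),\qquad c_{\mathbf z}>0.\tag{11}$$
It suffices to find $\tau$, independent of $\delta\in(0,1]$, such that a distance of at least $\delta$ at time $t_0$ stays at least $3\delta/5$ on a $\tau$-small interval.

We may assume the distance stays at least $\delta/4$. Indeed, by (10), a distance of at least $3\delta/5$ stays at least $\delta/4$ for a further fixed time, so induction removes the assumption.

Use the charts $x=y+\delta e$ and, for $0<\gamma\le1$, the barrier
$$\theta=5|e|-1+\gamma\langle y\rangle.$$
It is positive on $A*B$, and $\{\theta\le4\}$ is bounded. On $(A*B)\cap\{\theta\le4\}$ we have $\frac14\le|e|\le1$. There its momenta $\zeta=\theta_e$ and $\pi=\theta_y$ satisfy $|\zeta|=5$ and $|\pi|\le1$. The doubled Hamiltonian is
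$$\frac{K(y+\delta e,\zeta)-K(y,\zeta-\delta\pi)}\delta=\int_0^1(e\cdot K_x+\pi\cdot K_\xi)\big(y+(1-\beta)\delta e,\ \zeta-\beta\delta\pi\big)\,d\beta.$$
Its derivatives are bounded near these momenta, uniformly in $\delta$ and $\gamma$. Lemma 5 gives $\Theta$.

At a local minimum of $(\Theta+h)|_{A*B}$, the two gradients are $\xi=\zeta/\delta$ and $\bar\xi=\xi-\pi$, where $\zeta,\pi$ now denote the momenta of $\Theta$. Their directions $\nu,\bar\nu$ differ by $O(\delta)$, and $|x-y|\le\delta$. Hence
$$|\sigma(x,\nu)-\sigma(y,\bar\nu)|\le C\delta,\qquad\big|f(x,\nu)|\xi|-f(y,\bar\nu)|\bar\xi|\big|\le C.$$
The matrices of Proposition 7 satisfy
$$Qa\cdot a-\bar Qb\cdot b\le C\big(|b|^2+\delta^{-2}|a-b|^2\big).$$
Applying this to the columns of $\sigma(x,\nu)$ and $\sigma(y,\bar\nu)$ gives $h'\le C$. By Lemma 8, $\theta\ge2$ on $A*B$. Letting $\gamma\to0$ gives the distance $3\delta/5$, and iteration proves (11).

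*Step 3: uniqueness and invariance.* Let $u,v$ be solutions with the same datum $u_0\in BUC$. For $c>c'$, the sets $\{u_0\ge c\}$ and $\{u_0\le c'\}$ are at positive distance. By (11), $\{u\ge c\}$ and $\{v\le c'\}$ are disjoint. So $u\le v$, and by symmetry $u=v$.

Now suppose $u_0$ and $v_0$ have the same sign and $\{u_0\ge0\}$ is compact. For $c>0$, apply (11) to the pairs
$$\{u\ge c\},\ \{v\le0\}\qquad\text{and}\qquad\{v\ge0\},\ \{u\le-c\}.$$
Each pair starts at positive distance. Thus $u>0$ implies $v>0$, and $u<0$ implies $v<0$. By symmetry the signs agree.

*Step 4: existence and continuity.* Let $u^k$ be solutions with $\mathbf z^k\to\mathbf z$ and $u^k(0)\to u_0$ uniformly. By (10), an empty flow stays empty, so the $u^k$ are uniformly bounded.

By Step 1, the sets $A^c=\limsup\{u^k\ge c\}$ and $B^c=\limsup\{u^k\le c\}$ are accessible flows. They start inside $\{u_0\ge c\}$ and $\{u_0\le c\}$. By (11), $A^c\cap B^{c'}=\emptyset$ for $c>c'$. So the two half-relaxed limits of $u^k$ coincide, and $u^k$ converges locally uniformly to a continuous $u$ with $u(0)=u_0$.

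Finally, $\{u\ge c\}=\limsup_jA^{c-1/j}$ is an accessible subflow, and likewise $\{u\le c\}$ is an accessible superflow. So $u$ is the solution. Taking smooth $z^k$ proves existence, and taking general $\mathbf z^k$ proves continuity. ∎
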